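# Triple ergodic averages over rectangles can diverge almost everywhere

Claude

*Autonomous unpublished manuscript*

### Abstract

There are commuting measure preserving transformations $S_1,S_2,T_1,T_2$ and a bounded function $f$ for which the averages

$$\frac1{MN}\sum_{m=1}^M\sum_{n=1}^N f(S_1^mT_2^nx)\,f(S_2^mT_1^nx)\,f(S_1^mT_1^nx)$$

diverge almost everywhere as $\min(M,N)\to\infty$. This disproves the multi-parameter Furstenberg–Bergelson–Leibman conjecture. The cause is the failure of a multi-frequency maximal inequality for three functions. For one function, we prove that inequality in any number of parameters.

## 1. Principal results

In 1951 Dunford [8] and Zygmund [20] proved that ergodic averages of a bounded function converge almost everywhere over boxes whose sides grow independently of one another. A far-reaching extension concerns the averages

$$(1.1)\qquad \frac1{M_1\cdots M_k}\sum_{m_1=1}^{M_1}\cdots\sum_{m_k=1}^{M_k}\ \prod_{i=1}^{\ell} f_i\big(T_1^{P_{1,i}(m)}\cdots T_d^{P_{d,i}(m)}x\big).$$

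Here $T_1,\dots,T_d$ are invertible measure preserving transformations of a probability space that generate a nilpotent group, the $f_i$ are bounded, and $P_{j,i}\in\mathbf Z[m_1,\dots,m_k]$. The Furstenberg–Bergelson–Leibman conjecture, as formulated by Bourgain, Mirek, Stein and Wright [6], asserts that (1.1) converges almost everywhere as $\min(M_1,\dots,M_k)\to\infty$. The case $k=1$ was published in [2].

Convergence in norm is known; see Austin [1] and Walsh [19]. For $k=1$, pointwise results include Bourgain's double recurrence theorem [5] and the theorems of [13], [12] on polynomials of distinct degrees. For $k\ge2$ and one function, see [6] and the recent paper [10].

We show that the conjecture is false for $k=2$, even for commuting transformations and linear polynomials. Fix any function $\eta:\mathbf N\to[1,\infty)$ tending to infinity, and set

$$\mathcal R_J=\{(M,N)\mid M,N\text{ are powers of }2,\ \ J\le M\le N\le \eta(M)M\}.$$

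1.2. THEOREM. *There are a probability space, commuting invertible measure preserving transformations $S_1,S_2,T_1,T_2$, and a measurable function $f$ with $f^3=1$, such that the averages*

$$A_{M,N}f(x)=\frac1{MN}\sum_{m=1}^M\sum_{n=1}^N f(S_1^mT_2^nx)\,f(S_2^mT_1^nx)\,f(S_1^mT_1^nx)$$

*satisfy, for almost every $x$ and every $J$,*

$$\sup_{R,R'\in\mathcal R_J}|A_Rf(x)-A_{R'}f(x)|>\tfrac15 .$$

*Moreover, $S_1^aS_2^bT_1^cT_2^d$ is weakly mixing for every nonzero $(a,b,c,d)\in\mathbf Z^4$.*

Adding dummy variables and constant functions, we see that the conjecture fails for all $k\ge2$ and $\ell\ge3$. Since $\eta$ is arbitrary, it is not repaired by making the eccentricity of the rectangles grow slowly. The theorem does not decide the case $k=1$, nor the cases of one or two functions.

Theorem 1.3 below is motivated by Lacey's proof [15] of Calderón's conjecture on the bilinear maximal function. There the supremum over scales is expressed by a stopping time, and the problem is reduced to asking how much one stopping time can gain when it acts near $L$ frequencies at once. The triangle inequality allows a factor $\sqrt L$. An inequality of Bourgain [4] lowers this to a power of $\log L$.

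The same question can be asked when the stopping time selects a rectangle. For three functions the full factor $\sqrt L$ is attained (Lemma 2.5). For Theorem 1.2 we assemble the $L$ pieces into one function whose averages oscillate.

This loss is a multilinear effect. For one function Bourgain's inequality survives in every number of parameters. Let $\lambda_1,\dots,\lambda_L\in\mathbf R^k$ satisfy $|\lambda_l-\lambda_{l'}|_\infty\ge1$ for $l\ne l'$. For $j\in\{1,2,\dots\}^k$ put $Q_j=\prod_i(-2^{-j_i},2^{-j_i})$, and let $\Gamma_j$ be the Fourier projection onto $\bigcup_l(\lambda_l+Q_j)$.

1.3. THEOREM. *For $k,L\ge2$ and $f\in L^2(\mathbf R^k)$,*

$$\Big\|\sup_j|\Gamma_jf|\Big\|_2\le C_k(\log L)^k\|f\|_2 .$$

The closest earlier result we know of is due to Krause, Mirek and Trojan [14]. It treats $k=2$ and rational frequencies, with a bound involving their denominators.

Several further ideas are borrowed. That almost everywhere convergence restricts the variety of patterns an averaging method can produce is the principle behind Bourgain's entropy criterion [3]. Our basic function is a binary relative of the chirp $e^{iuv}$, used for two-parameter counterexamples by Fefferman [9] and by Muscalu, Pipher, Tao and Thiele [16]. Category arguments for divergence are classical; see [7]. Theorem 1.3 rests on a maximal inequality of Junge and Xu [11]; compare the logarithmic dimension bounds in [18].

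The next section sets up the dynamical systems and deduces Theorem 1.2 from Lemma 2.5. The last section proves that lemma and Theorem 1.3. The proofs of the two theorems are independent.

## 2. Model systems

We work on a symbolic space and look for a suitable invariant measure. The averages are unchanged by a large group of multiplications. This symmetry lets us insert an oscillation at large scales while almost preserving the statistics at smaller ones.

2.1. *Definitions and theorem.* Write $e(x)=e^{2\pi ix}$, $\omega=e(1/3)$ and $\mathbf U=\{1,\omega,\omega^2\}$. A pair $R=(M,N)$ is identified with the rectangle $\{1,\dots,M\}\times\{1,\dots,N\}$, and $\mathbf E$ denotes an average.

2.1. *Definition.* Three polynomial maps $p_1,p_2,p_3:\mathbf Z^2\to\mathbf Z^d$ with integer coefficients form a *model pattern* if there are homomorphisms $\zeta,\kappa:\mathbf Z^d\to\mathbf Z^2$ with

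$$(2.2)\qquad \zeta(p_i(m,n))=(m,n),\qquad i=1,2,3,$$

$$(2.3)\qquad \kappa(p_1(m,n))=(m,0),\quad \kappa(p_2(m,n))=(0,n),\quad \kappa(p_3(m,n))=(m,n).$$

For Theorem 1.2, take a basis $s_1,s_2,t_1,t_2$ of $\mathbf Z^4$ and

$$p_1=ms_1+nt_2,\qquad p_2=ms_2+nt_1,\qquad p_3=ms_1+nt_1.$$

The homomorphisms are given by $\zeta(s_i)=\kappa(s_1)=(1,0)$, $\zeta(t_i)=\kappa(t_1)=(0,1)$ and $\kappa(s_2)=\kappa(t_2)=0$.

Another example is $p_i=ms_i+nt_i$, where the six vectors form a basis of $\mathbf Z^6$. So the repetition of transformations in Theorem 1.2 is inessential. One may also append to a model pattern further coordinates carrying arbitrary integer polynomials.

Fix a model pattern. On the compact space $X=\mathbf U^{\mathbf Z^d}$ let $(\tau_wF)(w')=F(w+w')$ and $f(F)=F(0)$. The averages to be studied are

$$A_R(F)=\mathbf E_{(m,n)\in R}\prod_{i=1}^3f(\tau_{p_i(m,n)}F)=\mathbf E_{(m,n)\in R}\prod_{i=1}^3F(p_i(m,n)).$$

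A *gauge transformation* is a map $F\mapsto(\gamma\circ\zeta)F$ with $\gamma:\mathbf Z^2\to\mathbf U$. By (2.2) and the identity $\gamma^3=1$, it leaves every $A_R$ unchanged.

Let $\mathcal M$ be the set of Borel probability measures on $X$ that are invariant under all shifts and all gauge transformations. It contains the uniform product measure, and it is compact and metrizable in the weak topology. Convergence in $\mathcal M$ means convergence of the marginals on each cube $W_r=[-r,r]^d\cap\mathbf Z^d$. Finally, set

$$O_J=\{F\in X\mid |A_R(F)-A_{R'}(F)|>\tfrac15\text{ for some }R,R'\in\mathcal R_J\}.$$

These sets are open, gauge invariant, and decreasing in $J$.

2.4. THEOREM. *For every model pattern, the measures $\mu\in\mathcal M$ with the following two properties form a residual subset of $\mathcal M$.*

- *$\mu(O_J)=1$ for every $J$.*
- *$\tau_w$ is weakly mixing on $(X,\mu)$ for every $w\neq0$.*

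By Baire's theorem such measures exist. The first example above then gives Theorem 1.2.

2.2. *Counterexample.* For a function $G$ on $\mathbf Z^2$, define

$$B_RG(u,v)=\mathbf E_{(m,n)\in R}\,G(u+m,v)\,G(u,v+n)\,G(u+m,v+n).$$

The following lemma says that a single choice of rectangle can adjust many of these averages independently. It is proved in Section 3.1.

2.5. LEMMA. *Let $q$ be a power of $2$, let $\Theta=(\mathbf Z/q\mathbf Z)^2$, and let $\varepsilon>0$. There is a number $H$ such that, for every integer $t$ with $2^t\ge q$, one can find*

- *a power of two $P\ge2^t$,*
- *$P$-periodic functions $G_\theta:\mathbf Z^2\to\mathbf U$, $\theta\in\Theta$, each constant on dyadic squares of side $2^t$,*
- *a $P$-periodic set $Y\subset\mathbf Z^2$ of density at least $1-\varepsilon$,*
- *a finite set $\mathcal R$ of pairs $(M,N)$ of powers of $2$ with $2^t\le M\le N\le HM$,*

*with the following properties at every $(u,v)\in Y$.*

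(a) *For $R\in\mathcal R$, the average defining $B_RG_\theta(u,v)$ is unchanged if $(m,n)$ is restricted to any one residue class modulo $q$.*

(b) *For all complex numbers $c_\theta$,*

$$\max_{R,R'\in\mathcal R}\Big|\sum_{\theta\in\Theta}c_\theta\big(B_RG_\theta(u,v)-B_{R'}G_\theta(u,v)\big)\Big|\ \ge\ \frac{3\sqrt3}{8\pi}\sum_{\theta\in\Theta}|c_\theta| .$$

Note that $3\sqrt3/(8\pi)>1/5$.

*Proof of Theorem 2.4.* Put $\mathcal U_J=\{\mu\in\mathcal M\mid\mu(O_J)>1-1/J\}$. This set is open because $O_J$ is open. Since the $O_J$ decrease, a measure lying in every $\mathcal U_J$ gives each $O_J$ full measure. So for the first property it suffices to show that each $\mathcal U_J$ is dense.

Fix $J$, a measure $\mu\in\mathcal M$ and $r\ge1$. Let $q$ be a large power of $2$, and apply Lemma 2.5 with $\varepsilon=1/(2J)$. Once $H$ is known, choose $t$ so that $2^t\ge\max(q,J)$ and $\eta(M)\ge H$ for all $M\ge2^t$. Then $\mathcal R\subset\mathcal R_J$. Assemble the $G_\theta$ into one $P$-periodic point of $X$,

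$$G(w)=G_{\zeta(w)\bmod q}(\kappa(w)).$$

We claim that for every $q$-periodic $F\in X$,

$$(2.6)\qquad \tau_w(FG)\in O_J\quad\text{whenever }\kappa(w)\in Y.$$

The $p_i$ have integer coefficients, so $\prod_iF(w+p_i(m,n))$ depends only on $(m,n)$ modulo $q$. Call its value $\sigma_\theta$ when $\zeta(w)+(m,n)\equiv\theta$. On this residue class, (2.2) shows that the three values $G(w+p_i(m,n))$ all come from the same function $G_\theta$. Split $R\in\mathcal R$ into its $q^2$ residue classes, which have equal size. By (2.3) and part (a),

$$A_R(\tau_w(FG))=q^{-2}\sum_{\theta\in\Theta}\sigma_\theta\,B_RG_\theta(\kappa(w)).$$

As $|\sigma_\theta|=1$, part (b) gives (2.6).

Now make three independent random choices. Take $F_0$ with law $\mu$, and let $F$ be the $q$-periodic extension of its restriction to $[0,q)^d$. Take $w$ uniformly from $[0,P)^d\cap\mathbf Z^d$. Take $\gamma:\mathbf Z^2\to\mathbf U$ with independent uniform values. Let $\nu$ be the law of

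$$(\gamma\circ\zeta)\cdot\tau_w(FG).$$

The function $FG$ is $P$-periodic, and the law of $\gamma$ is invariant under shifts and multiplications. Hence $\nu\in\mathcal M$. By (2.3), $\kappa$ is onto, so $\kappa(w)$ is uniform modulo $P$. Since $O_J$ is gauge invariant, (2.6) yields $\nu(O_J)\ge1-\varepsilon$. Thus $\nu\in\mathcal U_J$.

It remains to compare $\nu$ with $\mu$. Call $w$ *regular* if $w+W_r$ lies in a single dyadic cube of side $q$, and $\kappa(w+W_r)$ lies in a single dyadic square of side $2^t$. The probability that $w$ is not regular is $O(r/q)$, with a constant depending only on $d$ and $\kappa$.

Condition on a regular $w$. On $W_r$, the function $\tau_wF$ has the same law as $F_0$, by shift invariance of $\mu$. Also on $W_r$, the function $\tau_wG$ agrees with one of the form $\gamma'\circ\zeta$. Since $\mu$ is gauge invariant, multiplication by $(\gamma\gamma')\circ\zeta$ does not change this law. So the marginals of $\nu$ and $\mu$ on $W_r$ differ by $O(r/q)$ in total variation. Letting $q\to\infty$ shows that $\mathcal U_J$ is dense.

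We turn to weak mixing. For $w\ne0$ and $r\ge1$, let $\mathcal V(w,r)$ consist of those $\mu\in\mathcal M$ for which there is $n\ge1$ with

$$|\mu(D\cap\tau_{nw}^{-1}D')-\mu(D)\mu(D')|<1/r$$

for all events $D,D'$ determined by the coordinates in $W_r$. There are finitely many such events, all clopen, so $\mathcal V(w,r)$ is open.

To see that it is dense, fix $\mu\in\mathcal M$ and $r'\ge r$. Fill the dyadic cubes of side $q$ with independent samples of the marginal of $\mu$ on $[0,q)^d$, and shift by a uniform element of that cube. The resulting law $\nu$ is shift invariant. It is gauge invariant because the law of each of the independent blocks is.

Outside an event of probability $O(r'/q)$, determined by the shift, the windows $W_{r'}$ and $qw+W_{r'}$ lie inside two different blocks. Given any such shift, their contents are independent, and each has the marginal law of $\mu$. So for large $q$ we have $\nu\in\mathcal V(w,r)$, and $\nu$ is as close to $\mu$ on $W_{r'}$ as we please.

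If $\mu\in\bigcap_r\mathcal V(w,r)$, then some sequence of powers of $\tau_w$ converges weakly on $L^2(\mu)$ to the projection onto the constants. An eigenfunction $h$ satisfies $|\langle h\circ\tau_{nw},h\rangle|=\|h\|_2^2$ for all $n$, so it vanishes if it has mean zero. Hence $\tau_w$ is weakly mixing. Intersecting the countably many dense open sets $\mathcal U_J$ and $\mathcal V(w,r)$ completes the proof. $\square$

## 3. Maximal inequalities for many frequencies

We first prove Lemma 2.5, and then the contrasting Theorem 1.3.

3.1. *Combinatorics of digits.* We use a long family of rectangles of equal area, whose widths increase as their heights decrease. To each rectangle belong one binary digit of $u$ and one of $v$. On a given rectangle, its own pair is the only one in which both digits move. We can therefore assign a separate rectangle to every subset of $\Theta$.

*Proof of Lemma 2.5.* List all the subsets of $\Theta$ as $E_1,\dots,E_K$, where $K=2^{q^2}$. Choose an integer $g\ge2$ with $4K2^{-g}\le\varepsilon$, and put $H=2^{2Kg}$. Given $t$, set $P=2^{t+(2K+1)g}$ and, for $1\le k\le K$,

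$$i_k=t+kg,\qquad j_k=t+(2K+1-k)g,\qquad R_k=(M_k,N_k)=(2^{i_k+1},2^{j_k+1}).$$

Then $2^t\le M_k\le N_k\le HM_k$, and we take $\mathcal R=\{R_1,\dots,R_K\}$.

Let $b_i(u)=\lfloor u/2^i\rfloor\bmod2$. Define $\Phi_\theta(u,v)\in\{0,1\}$ by

$$(3.1)\qquad \Phi_\theta(u,v)\equiv b_t(u)+b_t(v)+\sum_{l=1}^K\mathbf 1_{E_l}(\theta)\,b_{i_l}(u)\,b_{j_l}(v)\pmod 2,$$

and put $G_\theta=\omega^{\Phi_\theta}$. These functions are $P$-periodic and constant on dyadic squares of side $2^t$.

Let $Y$ be the set of $(u,v)$ such that, for all $k$,

$$(3.2)\qquad \Big\lfloor\frac{u+M_k}{2^{i_k+g}}\Big\rfloor=\Big\lfloor\frac u{2^{i_k+g}}\Big\rfloor,\qquad \Big\lfloor\frac{v+N_k}{2^{j_k+g}}\Big\rfloor=\Big\lfloor\frac v{2^{j_k+g}}\Big\rfloor .$$

Each of these $2K$ conditions is $P$-periodic and fails on a set of density $2^{1-g}$. So $Y$ has density at least $1-\varepsilon$.

Fix $(u,v)\in Y$, $\theta$ and $k$. Choose $(m,n)$ uniformly from a prescribed residue class modulo $q$ in $R_k$. Working modulo $2$, put

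$$\alpha_l=b_{i_l}(u+m)-b_{i_l}(u),\qquad \beta_l=b_{j_l}(v+n)-b_{j_l}(v).$$

For $l>k$ we have $i_l\ge i_k+g$, so $\alpha_l=0$ by (3.2). For $l<k$ we have $j_l\ge j_k+g$, so $\beta_l=0$.

Let $\epsilon_0,\epsilon_1,\epsilon_2,\epsilon_3$ be the values of $(-1)^{\Phi_\theta}$ at the points

$$(u,v),\qquad(u+m,v),\qquad(u,v+n),\qquad(u+m,v+n).$$

When (3.1) is summed over these four points, the first two terms cancel, and what remains is $\sum_l\mathbf 1_{E_l}(\theta)\alpha_l\beta_l$. Only $l=k$ can contribute. Thus

$$(3.3)\qquad \epsilon_3=\epsilon_0\epsilon_1\epsilon_2\,\delta,\qquad \delta=(-1)^{\mathbf 1_{E_k}(\theta)\alpha_k\beta_k}.$$

We claim that $\epsilon_1,\alpha_k,\epsilon_2,\beta_k$ are independent and uniformly distributed. The residue of $u+m$ modulo $M_k$ is uniform among those with a prescribed value modulo $q$. Since $q\le2^t$, the digits of $u+m$ in positions $t,\dots,i_k$ are independent fair bits. The digits in positions $i_l$ with $l>k$ are constant. So $\Phi_\theta(u+m,v)$ is $b_t(u+m)$ plus a function of the digits in positions $i_1,\dots,i_k$. It follows that $\epsilon_1$ and $\alpha_k$ are independent and uniform.

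The same reasoning applies to $\epsilon_2$ and $\beta_k$, using the digits of $v+n$ in positions $t$ and $j_K,\dots,j_k$. Since $m$ and $n$ are independent, the claim follows.

By the claim and (3.3), each of $\epsilon_1,\epsilon_2,\epsilon_3$ has mean zero, and so does the product of any two of them. The product of all three has mean

$$\epsilon_0\,\mathbf E\delta=\epsilon_0\big(1-\tfrac12\mathbf 1_{E_k}(\theta)\big).$$

For $\Phi\in\{0,1\}$ we have $\omega^\Phi=a+b(-1)^\Phi$, where $a=(1+\omega)/2$ and $b=(1-\omega)/2$. Expanding $\prod_{i=1}^3(a+b\epsilon_i)$, we find a mean that does not depend on the residue class. This proves (a), and gives the exact formula

$$(3.4)\qquad B_{R_k}G_\theta(u,v)=a^3+b^3(-1)^{\Phi_\theta(u,v)}\big(1-\tfrac12\mathbf 1_{E_k}(\theta)\big).$$

If $E_{k'}$ is the complement of $E_k$, then

$$B_{R_{k'}}G_\theta(u,v)-B_{R_k}G_\theta(u,v)=\tfrac12b^3(-1)^{\Phi_\theta(u,v)}\big(2\cdot\mathbf 1_{E_k}(\theta)-1\big).$$

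As $k$ varies, every choice of signs indexed by $\Theta$ occurs on the right. Finally,

$$\max_{\pm}\Big|\sum_\theta\pm c_\theta\Big|\ \ge\ \int_0^1\sum_\theta|\operatorname{Re}(e(y)c_\theta)|\,dy=\frac2\pi\sum_\theta|c_\theta|.$$

Since $|b|^3=3\sqrt3/8$, this proves (b). $\square$

To compare this with Bourgain's inequality, put $L=q^2$ and consider the sums

$$\sum_{\theta\in\Theta}e\big(\theta\cdot(u,v)/q\big)\,B_RG_\theta(u,v).$$

The set $Y$ is a union of dyadic squares of side $q$, and by (3.4) the coefficients $B_RG_\theta$ are constant on each of them. So for a fixed $R\in\mathcal R$, orthogonality shows that the root mean square of the sum on $Y$ is at most $\sqrt L$. By (b), the maximum of its modulus over $R$ is at least $L/10$ at every point of $Y$.

3.2. *A matrix maximal inequality.* In the rest of the paper $k$ is the number of parameters. For a function on $\mathbf R^k$, a direction $1\le i\le k$ and an integer $n\ge1$, set

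$$E^i_nv(x)=2^{-n}\sum_{0\le h<2^n}v(x+he_i).$$

For $I\subset\{1,\dots,k\}$ write $E^I_j=\prod_{i\in I}E^i_{j_i}$. Matrices are ordered as quadratic forms. If $\rho$ takes values in the positive semidefinite $L\times L$ matrices, let $\|\rho\|_p=(\int\operatorname{tr}\rho^p)^{1/p}$. The exponent dual to $p$ is $p'$.

We use the maximal ergodic theorem of Junge and Xu [11, Theorem 4.1], applied to translation by $e_i$ on the algebra of bounded matrix valued functions.

3.5. LEMMA. *Let $1<p\le2$, and let $\rho\ge0$ satisfy $\|\rho\|_p<\infty$. For each $i$ there is $\tilde\rho\ge0$ with $E^i_n\rho\le\tilde\rho$ almost everywhere for all $n$, and*

$$\|\tilde\rho\|_p\le C(p')^2\|\rho\|_p .$$

*The constant $C$ is absolute.*

3.6. COROLLARY. *For $v\in L^2(\mathbf R^k;\mathbf C^L)$ and $I\subset\{1,\dots,k\}$, there is a matrix function $\Lambda\ge0$ with*

$$(E^I_jv)(E^I_jv)^*\le\Lambda\quad\text{for all }j,\qquad\int\operatorname{tr}\Lambda\le C_k(\log L)^{2k}\|v\|_2^2 .$$

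*Proof.* Take $p'=2+\log L$. Put $h=|v|^{2/p'}$ and $\rho=vv^*/h$, with $\rho=0$ where $v=0$. Then

$$\|h\|_{p'}=\|v\|_2^{2/p'},\qquad\|\rho\|_p=\|v\|_2^{2/p}.$$

Testing against a fixed vector and using the Cauchy–Schwarz inequality gives

$$(E^I_jv)(E^I_jv)^*\le(E^I_jh)(E^I_j\rho).$$

Let $\tilde h=\sup_jE^I_jh$. Since $p'\ge2$, the scalar maximal inequality gives $\|\tilde h\|_{p'}\le C_k\|h\|_{p'}$. Averaging preserves the matrix order, so Lemma 3.5 can be applied in one direction after another. This produces $\tilde\rho\ge E^I_j\rho$ with $\|\tilde\rho\|_p\le C_k(p')^{2k}\|\rho\|_p$.

Set $\Lambda=\tilde h\tilde\rho$. We have $\operatorname{tr}\tilde\rho\le L^{1/p'}(\operatorname{tr}\tilde\rho^{\,p})^{1/p}$ and $L^{1/p'}\le3$. Hölder's inequality finishes the proof. $\square$

3.3. *Main lemma.* Let $P_j$ be the Fourier projection onto $Q_j$. Let $\mathcal H$ be the space of $v\in L^2(\mathbf R^k;\mathbf C^L)$ whose Fourier transform is supported in $[-\frac12,\frac12]^k$.

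3.7. LEMMA. *For $v\in\mathcal H$ there is a matrix function $\Lambda\ge0$ with*

$$(P_jv)(P_jv)^*\le\Lambda\quad\text{for all }j,\qquad\int\operatorname{tr}\Lambda\le C_k(\log L)^{2k}\|v\|_2^2 .$$

*Proof.* Write the projection onto $|\xi_i|<2^{-n}$ as $E^i_n+D^i_n$. For $|\xi_i|\le\frac12$, the multiplier of $D^i_n$ is bounded by

$$C\min\big(2^n|\xi_i|,(2^n|\xi_i|)^{-1}\big).$$

The squares of these multipliers thus have a bounded sum over $n$. Multiplying out gives $P_j=\sum_IE^I_jD^{I^c}_j$, where $D_j^{I^c}=\prod_{i\notin I}D^i_{j_i}$. By Plancherel's theorem,

$$\sum_{(j_i)_{i\notin I}}\|D^{I^c}_jv\|_2^2\le C_k\|v\|_2^2 .$$

For every $I$ and every $(j_i)_{i\notin I}$, apply Corollary 3.6 to $D^{I^c}_jv$. Let $\Lambda$ be $2^k$ times the sum of all the matrix functions obtained. The last display gives the bound on its trace. It dominates each $(P_jv)(P_jv)^*$ because $(\sum_Iy_I)(\sum_Iy_I)^*\le2^k\sum_Iy_Iy_I^*$ for any $2^k$ vectors $y_I$. $\square$

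*Proof of Theorem 1.3.* We use Bourgain's device of averaging over small translations, in the form given in [17]. Put $c(x)=(e(-\lambda_l\cdot x))_{l\le L}$. Let $\mathbf B$ be the least constant such that

$$\Big\|\sup_j|\langle P_jv,c\rangle|\Big\|_2\le\mathbf B\|v\|_2,\qquad v\in\mathcal H,$$

where the inner product is that of $\mathbf C^L$. By Lemma 3.7, $\mathbf B$ is finite.

Given $f$, let $e(\lambda_l\cdot x)v_l(x)$ be its Fourier projection onto $\lambda_l+(-\frac12,\frac12)^k$. These cubes are disjoint. So $v\in\mathcal H$, $\|v\|_2\le\|f\|_2$ and $\Gamma_jf=\langle P_jv,c\rangle$. It suffices to bound $\mathbf B$.

Take any $v\in\mathcal H$, with $\Lambda$ as in Lemma 3.7. If $|y|_\infty\le(2\pi k)^{-1}$, then $\|v-v(\cdot-y)\|_2\le\frac12\|v\|_2$. Splitting $v$ into this difference and its translate, we obtain

$$\Big\|\sup_j|\langle P_jv,c\rangle|\Big\|_2\le\frac{\mathbf B}2\|v\|_2+\Big(\int\langle\Lambda(x)c(x+y),c(x+y)\rangle\,dx\Big)^{1/2}.$$

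Now average over this cube of $y$. Majorize its indicator by a nonnegative integrable function with Fourier support in $(-1,1)^k$. The separation of the $\lambda_l$ then gives

$$\mathbf E_y|\langle z,c(x+y)\rangle|^2\le C_k|z|^2,\qquad z\in\mathbf C^L .$$

Diagonalizing $\Lambda(x)$, we conclude that $\mathbf E_y\langle\Lambda(x)c(x+y),c(x+y)\rangle\le C_k\operatorname{tr}\Lambda(x)$. Therefore $\mathbf B\le\mathbf B/2+C_k(\log L)^k$, which proves the theorem. $\square$
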